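\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\DD{\overline{\mathbb D}}
\newcommand\Al{{\mathbb A}}
\newcommand\p{\partial}
\renewcommand\a{\alpha}
\renewcommand\l{\lambda}
\newcommand\z{\zeta}
\newcommand\ve{\varepsilon}
\newcommand\vt{\vartheta}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Zero curvature and Majda's conjecture]{Zero curvature and Majda's conjecture\\ on linearly degenerate systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
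Majda conjectured in 1984 that a smooth solution of a totally linearly degenerate hyperbolic system can break down only by leaving every compact subset of the state space. We study this problem through the conformal structure that the symbol induces on solutions.

For two-component systems in $2+1$ dimensions that express a zero-curvature condition for this structure, we prove the conjecture for smooth data of arbitrary size. One of them, the dispersionless Hirota system, has a global solution for all smooth positive Cauchy data. The estimates come from holomorphic discs in a twistor space determined by the data.

We then show that the conjecture is false in general. There are timelike minimal graphs over $\RR^{1+4}$, with smooth compactly supported data, that develop a gradient catastrophe while staying in a compact subset of the state space.
\end{abstract}

\maketitle
\tableofcontents

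\section{Introduction and main results}\label{S1}

Smooth solutions of quasilinear hyperbolic systems usually end in a gradient catastrophe: the solution stays bounded and its first derivatives blow up. The standard mechanism is the dependence of the speed of a wave on its own amplitude, and systems without such dependence are called totally linearly degenerate. Majda \cite[p.~89]{Ma} conjectured that for these systems the catastrophe never occurs, whatever the dimension and the size of the data.

For two equations in one space variable this is a classical theorem \cite{RS}. In several space variables there is an extensive theory for small data, for instance for wave equations with null conditions \cite{Ali}, timelike minimal submanifolds \cite{Li,AAI} and symmetric flows of the Chaplygin gas \cite{Go}. For the integrable Pavlov equation, inverse scattering gives global solutions under a smallness assumption \cite{GSW}. Ferapontov, Khusnutdinova and Klein \cite{FKK} gave numerical and analytical evidence against breakdown for linearly degenerate systems in $2+1$ dimensions. We know of no proof for arbitrary data for a fully coupled multidimensional system, and of no counterexample.

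Our approach follows Kruglikov and Makhmali \cite{KM}. Extending \cite{FK,CK}, they identify dispersionless integrability with a zero-curvature condition for the geometry that the symbol defines on solutions. In \cite[\S4.4]{KM} they pass to a bundle of discs, on which this condition becomes the integrability of a CR structure. We apply this passage to an evolution problem. The resulting complex structure is conserved by the evolution, and this turns a hyperbolic a priori estimate into an elliptic one.

\subsection{Linear degeneracy and conformal structures on solutions}\label{S1.1}

Consider a system
\begin{equation}\label{sys}
\sum_{\mu=0}^d A^\mu(U)\,\p_\mu U=0,\qquad x^0=t,
\end{equation}
where $U$ takes values in a connected open set $G\subset\RR^N$, the matrices $A^\mu$ are smooth and $A^0$ is invertible. Its symbol is $A(\xi)=\sum\xi_\mu A^\mu$. We assume \emph{hyperbolicity with constant multiplicities}: for $(\xi_1,\dots,\xi_d)\ne0$ the matrix $(A^0)^{-1}\sum_{j\ge1}\xi_jA^j$ is diagonalizable over $\RR$, and the multiplicities of its eigenvalues $\tau_k(U,\xi)$ are constant. The system is \emph{totally linearly degenerate} if $r\cdot\nabla_U\tau_k=0$ for all $k$, $U$, $\xi$ and all $r$ in the $k$-th eigenspace. (If speeds are allowed to cross, the problem has a trivial answer: the system $u_t+wu_x=0$, $w_t+uw_x=0$ contains the Hopf equation.)

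\begin{conjecture}[Majda]
Let $U$ be a solution on $[0,T)\times\RR^d$ of a totally linearly degenerate system of conservation laws, whose initial value differs from a constant by an element of $H^s$, $s>\frac d2+1$. If $U$ stays in a compact subset of $G$, then it continues in the same class beyond $T$.
\end{conjecture}

Now let $N=d=2$ and let the two speeds be distinct. Then $\det A(\xi)=0$ is a smooth conic with $dt$ in its interior. Every solution thus carries a Lorentzian conformal structure for which the planes $t=\mathrm{const}$ are spacelike. The null planes, or $\a$-planes, of this structure are the kernels of the covectors on the conic.

\begin{definition}\label{zc}
Such a system is a \emph{zero-curvature system} if its conic has a parametrization
\[
\a_\l=\a_{(0)}(U)+\l\,\a_{(1)}(U)+\l^2\a_{(2)}(U),\qquad \l\in\RR\cup\infty,
\]
by a real coframe $\a_{(i)}$ depending smoothly on $U\in G$, with the following property. A 1-jet of a map $U:\RR^3\to G$ satisfies \eqref{sys} if and only if it satisfies
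\begin{equation}\label{Frob}
\a_\l\wedge d\a_\l=0\quad\text{for all }\l.
\end{equation}
\end{definition}

In other words, the $\a$-planes form a dispersionless Lax pair without $\p_\l$-terms. The geometry on solutions is then a Veronese web, equivalently a hyper-CR Einstein--Weyl structure \cite{DK}.

\subsection{Examples}\label{S1.2}

In coordinates $y_1,y_2,y_3$, with subscripts denoting derivatives, consider the conservation laws
\begin{equation}\label{Hir}
w_1+v_2=0,\qquad (1/v)_2+(w/v)_3=0,\qquad v,w>0.
\end{equation}
Denote their left-hand sides by $E_1,E_2$ and put
\begin{equation}\label{Hira}
\a_\l=(1-\l)\,v\,dy_1+\l\,w\,dy_2+\l(\l-1)\,dy_3 .
\end{equation}
Then $\a_\l\wedge d\a_\l=\l(\l-1)(\l E_1+v^2E_2)\,dy_1\wedge dy_2\wedge dy_3$. The characteristic conic is
\begin{equation}\label{Hirc}
\xi_1\xi_2+v\,\xi_2\xi_3+w\,\xi_1\xi_3=0 .
\end{equation}
It is parametrized by $\a_\l$, and its interior contains the open positive octant. Hence \eqref{Hir} is a zero-curvature system for the time $t=y_1+y_2+y_3$. It is a first order form of the dispersionless Hirota equation $af_1f_{23}+bf_2f_{13}+cf_3f_{12}=0$, $a+b+c=0$, see \cite{Za,DK}.

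Another example is the Mikhalev--Pavlov system $u_2=w_1$, $u_3+w_2+uw_1-wu_1=0$, with $\a_\l=dy_1-(\l+u)\,dy_2-(\l^2+\l u-w)\,dy_3$. Here $t$ can be any linear function, and $G$ is a domain of states for which its level planes are spacelike.

Our last example lies outside this class. The graph of $\phi:\RR^{1+4}\to\RR^5$ in Minkowski space $\RR^{1+9}$ has the metric $g_{\mu\nu}=\eta_{\mu\nu}+\p_\mu\phi\cdot\p_\nu\phi$, where $\eta=\mathrm{diag}(-1,1,1,1,1)$. Put $v=\p_t\phi$, $p_j=\p_j\phi$ and $L(v,p)=-\sqrt{-\det g}$. The graph is minimal if
\begin{equation}\label{mem}
\p_tp_j-\p_jv=0,\qquad \p_tL_v+\sum_j\p_jL_{p_j}=0 .
\end{equation}
We regard \eqref{mem} as 25 conservation laws for $U=(v,p)$ in $G=\{|v|<1\}$.

\subsection{Main results}\label{S1.3}

Zero curvature excludes the gradient catastrophe.

\begin{theorem}\label{T1}
Every zero-curvature system is totally linearly degenerate. If $U$ is a smooth solution on $[0,T)\times\RR^2$, $T<\infty$, with values in a compact subset of $G$, then $\p U$ is bounded on bounded sets. In particular, if $U|_{t=0}$ is periodic or is constant outside a compact set, then $U$ continues smoothly beyond $T$.
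\end{theorem}

For the Hirota system the solution cannot leave the compact subsets of $G$ either. No smallness, decay or symmetry is assumed in the next statement.

\begin{theorem}\label{T2}
For any smooth positive functions $v,w$ on the plane $y_1+y_2+y_3=0$, system \eqref{Hir} has a unique smooth positive solution on all of $\RR^3$ with these Cauchy data.
\end{theorem}

Linear degeneracy alone is not enough, and Majda's conjecture is false.

\begin{theorem}\label{T3}
System \eqref{mem} is hyperbolic with constant multiplicities and totally linearly degenerate in $G$. It has a smooth solution $U=\p\phi$ on a slab $[0,T)\times\RR^4$, supported in a fixed ball, which takes values in a compact subset of $G$ and satisfies
\[
\sup_x|\nabla_xU(t,x)|\ge\frac{c}{T-t},\qquad c>0 .
\]
The same $U$ also solves a symmetric hyperbolic system \eqref{sys} on $G$ that has constant multiplicities and is totally linearly degenerate.
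\end{theorem}

As in elastodynamics, the conservative and the symmetric systems agree only on the constraint $\p_jp_k=\p_kp_j$. We do not claim that \eqref{mem} has a convex entropy, nor that the blow-up is stable.

The closest predecessors of Theorems \ref{T1} and \ref{T2} are two twistor constructions. Zakharevich \cite{Za} solved the Hirota equation locally, in the analytic category, by a nonlinear Riemann problem. LeBrun and Mason \cite{LM} used holomorphic discs to describe global Einstein--Weyl spaces by their scattering maps. We use discs to estimate a given solution in terms of its Cauchy data.

The proof of Theorem \ref{T3} uses a symmetry reduction and no twistor theory. It starts from a minimal cone of Lawson--Osserman type \cite{LO}. This cone, and the smooth minimal graphs spiralling around it, were found by Xu, Yang and Zhang \cite{XYZ}, following \cite{DY}. Obtaining self-similar solutions from such oscillation is a known device for wave maps \cite{Bi}. Curvature blow-up for timelike minimal hypersurfaces near the Simons cone was constructed in \cite{BMP}, but those hypersurfaces are not graphs over $\RR^{1+d}$.

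\smallskip

{\bf Structure of the paper.}
Section \ref{S2} describes zero-curvature systems and attaches a holomorphic disc to each point of a solution. Section \ref{S3} establishes compactness of these discs and proves Theorems \ref{T1} and \ref{T2}. Section \ref{S4}, which can be read independently, proves Theorem \ref{T3}. Section \ref{S5} lists what remains open.

\smallskip

{\bf Conventions.}
Smooth means $C^\infty$, up to the boundary where there is one. We use the standard local theory of symmetrizable hyperbolic systems \cite[Ch.~2]{Ma}, \cite[Ch.~16]{Ta}, which covers strictly hyperbolic $2\times2$ systems. It gives local existence and uniqueness in domains of dependence. It also gives continuation of a smooth solution, periodic or constant outside a compact set, as long as $U$ stays in a compact subset of $G$ and $\p U$ stays bounded.

\section{Geometry of zero-curvature systems in 3D}\label{S2}

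\subsection{The invariant cubic}\label{S2.1}

We first show that the conics of a zero-curvature system all pass through three fixed points, counted with multiplicity. Normal forms for the equations of Veronese webs are studied in \cite{KP}.

\begin{proposition}\label{cubic}
A zero-curvature system is totally linearly degenerate. After a constant real M\"obius change of $\l$, there are a real polynomial $c(\l)$ of degree three and a smooth map $s$ from $G$ to the units of the algebra $\Al=\RR[\l]/(c)$ such that, for a fixed $U_*\in G$,
\begin{equation}\label{modc}
\a_\l(U)\equiv s(U,\l)\,\a_\l(U_*)\mod c(\l).
\end{equation}
The map $s^{-1}ds:T_UG\to\Al/\RR$ is injective for every $U$.
\end{proposition}

\begin{proof}
In this proof $\a=\a_\l$ is a vector-valued function on $G$, and primes denote $\l$-derivatives. Since $\a\wedge\a'\wedge\a''$ is nonzero and independent of $\l$, we can write
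\begin{equation}\label{da}
d\a=\eta_2\,\a''+\eta_1\,\a'+\eta_0\,\a,
\end{equation}
where the $\eta_i$ are 1-forms on $G$ polynomial in $\l$. The form $\eta_2$ has degree at most 4, because $\a\wedge\a'$ is quadratic.

The matrices $A(\a_\mu)$, $\mu\in\PP^1$, form a smooth plane section of the quadric $\PP^1\times\PP^1$ of rank one matrices. This section has bidegree $(1,1)$. So the kernel of $A(\a_\mu)$ is spanned by $r(\mu)=r_0+\mu r_1$ for a local frame $r_0,r_1$ on $G$. Let $\theta^0,\theta^1$ be the dual coframe.

The 1-jet with differential $r(\mu)\otimes\a_\mu$ satisfies \eqref{sys}, hence \eqref{Frob}. As $\a_\mu=\a+(\mu-\l)\a'+\frac12(\mu-\l)^2\a''$, this means that
\[
2\eta_2(r_0+\mu r_1)=(\mu-\l)\,\eta_1(r_0+\mu r_1)\quad\text{for all }\l,\mu .
\]
Comparing powers of $\mu$ gives
\begin{equation}\label{eta}
\eta_1=2c\,\theta^0,\qquad \eta_2=c\,(\theta^1-\l\theta^0),
\end{equation}
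where $c=c(U,\l)$ has degree at most 3 in $\l$. For each $U$ it is a nonzero polynomial, since otherwise every 1-jet at $U$ would satisfy \eqref{Frob}. The coefficient $\eta_2$ measures the displacement of the conic transverse to itself, and $\eta_2(r(\mu))$ vanishes at $\l=\mu$. This is linear degeneracy.

As a binary cubic, $c$ is the greatest common divisor of the quartics $\eta_2(r)$, so its roots in $\CC\PP^1$ are invariantly defined. Near a given state choose $\l$ so that $\infty$ is not a root. Differentiating \eqref{da} and reducing modulo $c$ gives $d\eta_1\equiv d\eta_2\equiv0$. Thus $dc\wedge\theta^0\equiv dc\wedge\theta^1\equiv0$, that is, $dc\equiv0$ modulo $c$. The roots are therefore locally constant, hence constant on $G$, and we may take $c$ independent of $U$.

Now \eqref{da} reads $d\a\equiv\eta_0\a$ modulo $c$, and integration along paths gives \eqref{modc}. The factor $s$ is unique, because the components of $\a_\l(U_*)$ generate the unit ideal. Finally, suppose $s^{-1}ds(r)=\kappa\in\RR$. Then $d\a(r)-\kappa\a$ is quadratic in $\l$ and divisible by $c$, so it is zero. Hence $\eta_2(r)=0$, and $r=0$ by \eqref{eta}.
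\end{proof}

We represent $s(U,\cdot)$ by a polynomial of degree at most 2.

\subsection{The disc bundle}\label{S2.2}

Let $\l$ range over the closed upper half-plane together with $\infty$. We identify this set with the closed unit disc $\DD$ by $\z=(\l-i)/(\l+i)$. After division by $(\l+i)^2$ our family becomes
\[
\a=\vt+2\z\vt^0+\z^2\bar\vt ,
\]
where $\vt^0,\operatorname{Re}\vt,\operatorname{Im}\vt$ is a real coframe. The form $\z^{-1}\a$ is real for $|\z|=1$, and the conformal structure is represented by $|\vt|^2-(\vt^0)^2$.

Define a real vector $\tilde V$ by $\vt^0(\tilde V)=1+|\z|^2$ and $\vt(\tilde V)=-2\z$. Direct computation gives
\begin{equation}\label{aa}
\a(\tilde V)=0,\qquad \a\wedge\bar\a=(1-|\z|^2)\ \tilde V\lrcorner\,(\vt^0\wedge\vt\wedge\bar\vt).
\end{equation}
This vector is causal, so $V=\tilde V/dt(\tilde V)$ is a smooth function of $(U,\z)\in G\times\DD$.

Let $U$ be a smooth solution on $M=[0,T)\times\RR^2$ on which $V$ is bounded. We view $V$ as a vector field on $M\times\DD$ tangent to the slices $\z=\mathrm{const}$. By \eqref{Frob} there is a complex 1-form $\beta$ on $M$, depending smoothly on $\z\in\DD$, such that on $M\times\DD$
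\begin{equation}\label{int}
d\a\equiv\beta\wedge\a\mod d\z .
\end{equation}
Denote by $U_0,a,b$ the restrictions of $U,\a,\beta$ to the initial plane. By \eqref{aa},
\begin{equation}\label{nd}
a\wedge\bar a=(1-|\z|^2)\cdot(\text{a nowhere vanishing 2-form on }\RR^2),\qquad \z\in\DD .
\end{equation}
The form $a$ has no zeros, since $dt$ is not characteristic. Over the open disc, $a$ and $d\z$ are the $(1,0)$-forms of a complex structure on $\RR^2\times\mathbb D$. This is our twistor space, and it depends only on $U_0$.

For $p\in M$ follow the integral curve of $V$ from $(p,\z)$ back to $t=0$, and call the endpoint $(\Phi(p,\z),\z)$. Put
\[
\ell(p,\z)=-\int_0^{t(p)}\beta(V)\,dt,
\]
the integral being taken along this curve. Both $\Phi$ and $\ell$ are smooth on $M\times\DD$.

\begin{proposition}\label{discs}
With $a$ and $b$ evaluated at $(\Phi,\z)$, we have
\begin{gather}
a(\p_{\bar\z}\Phi)=0,\label{e1}\\
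a(\p_\mu\Phi)=e^{\ell}\,\a(\p_\mu),\qquad \mu=0,1,2,\label{e2}\\
\p_{\bar\z}\ell=b(\p_{\bar\z}\Phi),\qquad \operatorname{Im}\ell=0\ \text{ for }|\z|=1.\label{e3}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Pi(p,\z)=(\Phi(p,\z),\z)$. By \eqref{int}, $\mathcal L_V\a\equiv\beta(V)\a$ modulo $d\z$. Hence the 2-form $(\Pi^*a-e^\ell\a)\wedge d\z$ is invariant under $V$. It is annihilated by $V$, and its pullback to the transverse hypersurface $t=0$ is zero. So it vanishes:
\[
\Pi^*a\wedge d\z=e^\ell\a\wedge d\z .
\]
The components of this identity are \eqref{e1} and \eqref{e2}. Its exterior derivative gives $(\Pi^*b-d\ell-\beta)\wedge\a\wedge d\z=0$, and contraction with $\p_{\bar\z}$ yields the equation in \eqref{e3}. For $|\z|=1$ both $\z^{-1}\a$ and $V$ are real, so $\beta(V)$ is real.
\end{proof}

Equation \eqref{e1} says that the graph of $\Phi(p,\cdot)$ is a holomorphic disc in the twistor space. The values of $U$ at positive times do not enter this equation.

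\subsection{Recovering the solution from its discs}\label{S2.3}

\begin{lemma}\label{rec}
Let $\l_0$ be a root of $c$ of multiplicity $k$ with $\operatorname{Im}\l_0\ge0$. For every $p\in M$, as $\l\to\l_0$ in the closed upper half-plane,
\begin{equation}\label{e4}
s(U(p),\l)=e^{-\ell(p,\l)}\,s\bigl(U_0(\Phi(p,\l)),\l\bigr)+O(|\l-\l_0|^k).
\end{equation}
\end{lemma}

\begin{proof}
The form $\a_\l(U_*)$ is closed and $s(U,\l_0)\neq0$. So \eqref{modc} gives $d\a_\l=s^{-1}ds\wedge\a_\l+O(|\l-\l_0|^k)$, locally uniformly on $M$. Contracting with $V$ we get $\beta(V)=s^{-1}V(s)+O(|\l-\l_0|^k)$. It remains to integrate along $V$.
\end{proof}

We use \eqref{e4} only as an equality of $(k-1)$-jets at $\l_0$, so no uniformity of the remainder in $p$ is needed. Note that a non-real root of $c$ is simple.

\section{Proof of the regularity theorems}\label{S3}

\subsection{Compactness of discs}\label{S3.1}

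Equation \eqref{e1} degenerates on the unit circle. Nevertheless a $C^0$ bound controls all derivatives up to the boundary.

\begin{proposition}\label{comp}
For all $R$ and $k$ there is a constant $C=C(R,k,U_0)$ such that every smooth map $\Phi:\DD\to\RR^2$ satisfying \eqref{e1} and $|\Phi|\le R$ has $\|\Phi\|_{C^k(\DD)}\le C$.
\end{proposition}

\begin{proof}
Let $B\subset\RR^2$ be the closed ball of radius $R+1$. Below, ``bounded'' means bounded independently of $\Phi$.

\smallskip
{\bf 1. The interior.}
Write $a=a_1\,dz+a_2\,d\bar z$ with $z=x^1\pm ix^2$. By \eqref{nd} the sign can be chosen so that $|a_2|<|a_1|$ for $|\z|<1$. Multiply the Beltrami coefficient $a_2/a_1$ by a cutoff function of $z$ equal to 1 on $B$. The result is smooth, compactly supported in $z$ and holomorphic in $\z$. By \cite{AB,ES}, the normalized solution $Z(\z,z)$ of the Beltrami equation is smooth, holomorphic in $\z$, and a diffeomorphism in $z$.

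On $B$ the form $d_zZ$ is a multiple of $a$. So $Z(\z,\Phi(\z))$ is holomorphic by \eqref{e1}, and it is bounded on compact subsets of $\mathbb D$. Cauchy's estimates now bound all derivatives of $\Phi$ on such subsets.

\smallskip
{\bf 2. A coordinate at the boundary.}
Put $\z=e^{i\nu}$, $\nu=\sigma+i\tau$, and $\tilde a_\nu=\z^{-1}a$. This form is holomorphic in $\nu$ and real for $\tau=0$. Define a vector field $X$ on $\RR^2\times S^1$, tangent to the planes $\sigma=\mathrm{const}$, by $X\lrcorner\,(dx^1\wedge dx^2)=\tilde a_\sigma$. It has no zeros. By the Poincar\'e--Bendixson theorem, and since a closed planar orbit encloses a zero, no complete orbit of $X$ is contained in $B\times S^1$.

If a compact set contains no complete orbit of a vector field $X$, then $Xu=f$ has a smooth solution on that set for every smooth $f$ \cite[Theorem 6.4.1]{DH}. We can therefore solve $X(\log\rho)=-\operatorname{div}X$ on $B\times S^1$. Then $\rho\tilde a_\sigma$ is closed on $B$, so
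\[
d_x\psi=\rho\,\tilde a_\sigma,\qquad\rho>0,
\]
for a smooth real function $\psi(\sigma,x)$.

By Borel's lemma, extend $\psi$ and $\rho$ to smooth complex functions for $\tau\ge0$, with Taylor series in $\tau$ obtained by applying $\sum_j(i\tau\p_\sigma)^j/j!$. Call a smooth function of $(\nu,x)$ \emph{flat} if it vanishes to infinite order at $\tau=0$. Then $\p_{\bar\nu}\psi$ and $d_x\psi-\rho\tilde a_\nu$ are flat. The map
\[
\Psi=(\operatorname{Re}\psi,\ \tau^{-1}\operatorname{Im}\psi)
\]
is smooth up to $\tau=0$. By \eqref{nd}, its Jacobian in $x$ does not vanish for $x\in B$ and $\nu$ in a thin cylinder $S=\{0\le\tau\le\tau_0\}$.

Put $h(\nu)=\psi(\nu,\Phi(\nu))$. This function is bounded, and it is real for $\tau=0$. The inverse of $d_x\psi:\RR^2\to\CC$ is $\tau^{-1}$ times a smooth map. So the chain rule gives
\begin{equation}\label{dPhi}
\nabla\Phi=\tau^{-1}(L_0+L_1\nabla h),
\end{equation}
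where $L_0,L_1$ are fixed smooth functions evaluated at $(\nu,\Phi)$. By \eqref{e1} we have $\p_{\bar\nu}h=\p_{\bar\nu}\psi+(d_x\psi-\rho\tilde a_\nu)(\p_{\bar\nu}\Phi)$. Substituting \eqref{dPhi} we obtain
\begin{equation}\label{dh}
\p_{\bar\nu}h=F_0+F_1\nabla h,
\end{equation}
where $F_0,F_1$ are fixed flat functions evaluated at $(\nu,\Phi)$.

\smallskip
{\bf 3. Estimates up to the boundary.}
Let $\|\cdot\|_k$ be the norm of $W^{k,4}(S)$. We show by induction that $\|h\|_k$ is bounded for every $k$. This is clear for $k=0$, so assume it for some $k\ge0$.

By \eqref{dPhi}, a derivative of order $j\le k$ of $F_i(\nu,\Phi(\nu))$ is a sum of flat functions of $(\nu,\Phi)$ multiplied by products of derivatives of $h$ of total order at most $j$. The Gagliardo--Nirenberg inequalities then bound $\|F_i\|_k$.

Take cutoff functions $\chi,\chi_1$ of $\tau$, with values in $[0,1]$ and support in $\tau<\delta$, such that $\chi=1$ near $0$ and $\chi_1=1$ on the support of $\chi$. By \eqref{dh}, the function $u=\chi h$ satisfies $\p_{\bar\nu}u=\chi_1F_1\nabla u+f$ with $\|f\|_k$ bounded. For functions that are real on $\tau=0$ and vanish near $\tau=\tau_0$ we have the elliptic estimate $\|u\|_{k+1}\le C_k(\|\p_{\bar\nu}u\|_k+\|u\|_0)$, see \cite[Appendix B]{MS}. Together with Moser's product inequality it gives
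\[
\|u\|_{k+1}\le C_k'\Bigl(\sup|\chi_1F_1|\cdot\|u\|_{k+1}+\|\chi_1F_1\|_k\sup|\nabla u|+\|f\|_k+\|u\|_0\Bigr).
\]
Here $C_k'$ does not depend on $\delta$, and the second term can be omitted when $k=0$.

Since $F_1$ is flat, the first term is absorbed into the left-hand side when $\delta$ is small. For $k\ge1$ the second is absorbed by means of the inequality $\sup|\nabla u|\le\ve\|u\|_2+C_\ve\|u\|_0$. Thus $\|u\|_{k+1}$ is bounded. Step 1 applies where $\chi\neq1$, and the induction is complete.

So $h$ is bounded in every $C^k(S)$. Since $\operatorname{Im}h$ vanishes at $\tau=0$, the same is true of $\Psi(\nu,\Phi(\nu))=(\operatorname{Re}h,\tau^{-1}\operatorname{Im}h)$. Differentiating this identity and inverting $d_x\Psi$ bounds all derivatives of $\Phi$ on $S$.
\end{proof}

\subsection{The gradient estimate}\label{S3.2}

A smooth function $u$ on $\DD$ that is real on the circle is determined by $\p_{\bar\z}u$ up to a real constant. Schauder's estimates for this boundary problem give
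\begin{equation}\label{RH}
\|u-\operatorname{Re}u(0)\|_{C^k(\DD)}\le C_k\|\p_{\bar\z}u\|_{C^k(\DD)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Linear degeneracy was shown in Proposition \ref{cubic}. Let $U$ take values in a compact set $K\subset G$, so that $V$ is bounded. Let $p$ range over a bounded subset of $M$. We call a function of $(p,\z)$ \emph{controlled} if each of its $C^k(\DD)$ norms in $\z$ is bounded independently of $p$.

As $V$ is bounded, so is $\Phi$. By Proposition \ref{comp}, $\Phi$ is controlled. By \eqref{e3} and \eqref{RH}, $\ell$ is controlled up to a real summand depending only on $p$. Evaluating \eqref{e4} at $\l_0$ and using $U(p)\in K$, we see that $\operatorname{Re}\ell(p,\l_0)$ is bounded. Hence $\ell$ is controlled.

Next regard \eqref{e2} as two real linear equations for the vector $\p_\mu\Phi$. Their coefficients and right-hand sides are controlled. By \eqref{nd} and Cramer's rule, $(1-|\z|^2)\,\p_\mu\Phi$ is controlled. This function vanishes on the circle, because $\Phi$ is smooth on $M\times\DD$. Division by $1-|\z|^2$ therefore costs only one derivative, and $\p_\mu\Phi$ is controlled. Differentiating \eqref{e3} in $x^\mu$ and applying \eqref{RH} again, we find that $\p_\mu\ell$ is controlled up to a real summand depending only on $p$.

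An element of $\Al$ is determined by its $(k-1)$-jets at the roots $\l_0$ of Lemma \ref{rec}. Take the logarithmic derivative in $x^\mu$ of the equalities of jets \eqref{e4}. It follows that $s^{-1}ds(\p_\mu U)$ is bounded in $\Al/\RR$. By the injectivity in Proposition \ref{cubic} and the compactness of $K$, the derivative $\p_\mu U(p)$ is bounded.

If $U_0$ is periodic, so is $U$. If $U_0$ is constant outside a compact set, then $U$ is constant outside a bounded subset of $M$. In both cases $\p U$ is bounded on all of $M$, and the solution continues.
\end{proof}

\subsection{Global solutions of the Hirota system}\label{S3.3}

\begin{proof}[Proof of Theorem \ref{T2}]
The covectors $dy_i$ lie on the conic \eqref{Hirc}, on the boundary of the timelike half-cone containing $dt$. So a causal vector $V$ with $dt(V)=1$ satisfies $dy_i(V)\ge0$ and $\sum dy_i(V)=1$. Thus $V$ and the speed of propagation are bounded independently of the state.

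Assume first that $v=w=1$ outside a compact subset of the initial plane, and suppose that the maximal solution exists only for $t<T<\infty$. It equals $(1,1)$ outside a bounded set. On that set $\Phi$ is bounded. Proposition \ref{comp} and \eqref{RH} do not use the compact set $K$, so they show again that $\ell(p,\cdot)$ is bounded up to a real summand depending on $p$.

At $\l=0,1,\infty$ the form \eqref{Hira} equals $v\,dy_1$, $w\,dy_2$ and $dy_3$. The corresponding values of $\beta(V)$ are $V(\log v)$, $V(\log w)$ and $0$. Hence $\ell(p,\infty)=0$, so $\ell$ is bounded, and
\[
v(p)=e^{-\ell}\,v(\Phi)\big|_{\l=0},\qquad w(p)=e^{-\ell}\,w(\Phi)\big|_{\l=1}.
\]
Here $v(\Phi)$ and $w(\Phi)$ are initial values. Thus $(v,w)$ stays in a compact subset of the open quadrant. By Theorem \ref{T1} the solution continues beyond $T$, a contradiction.

For general data, multiply $\log v$ and $\log w$ by cutoff functions equal to 1 on larger and larger balls. By the uniform bound on the speed of propagation, the resulting global solutions eventually agree on each compact set. They define the required solution for $t\geq0$, and the same bound gives uniqueness. The symmetry $y\mapsto-y$ handles $t\le0$.
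\end{proof}

\section{A symmetry reduction and the counterexample}\label{S4}

\subsection{The symbol of timelike minimal graphs}\label{S4.1}

For $|v|<1$ the vector $\p_t$ is timelike for $g$ and the slices $t=\mathrm{const}$ are spacelike. Hence $g^{00}<0$ and $(g^{jk})$ is positive definite. A $g$-causal vector is also $\eta$-causal, so the speed of propagation is at most 1. The following facts are well known; we include a proof for completeness.

\begin{lemma}\label{LD}
System \eqref{mem} and the symmetric hyperbolic system
\begin{equation}\label{sym}
-g^{00}\p_tv-2g^{0j}\p_jv-g^{jk}\p_jp_k=0,\qquad g^{jk}(\p_tp_k-\p_kv)=0
\end{equation}
are both hyperbolic with constant multiplicities $(5,15,5)$ and totally linearly degenerate in $G$. For $U=\p\phi$ each is equivalent to $g^{\mu\nu}\p_\mu\p_\nu\phi=0$.
\end{lemma}

\begin{proof}
Replace $\p\phi$ by $\p\phi+\ve\,\xi\otimes w$, where $w\in\RR^5$. Put $b=w\cdot\p\phi$, and let $w^\perp$ be the component of $(0,w)$ normal to the graph. It is spacelike, and nonzero when $w\ne0$. The determinant of $g$ gets multiplied by
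\[
\bigl(1+\ve g^{-1}(\xi,b)\bigr)^2+\ve^2g^{-1}(\xi,\xi)\,|w^\perp|^2 .
\]
So the Hessian of $L$ on $\xi\otimes w$ equals $L\,g^{-1}(\xi,\xi)|w^\perp|^2$. This proves the last claim, and shows that $L_{vv}$ is positive definite.

For either system, a kernel vector of the symbol at $\xi$ with $\xi_0\ne0$ has the form $\xi\otimes w$. A nonzero vector of this form is in the kernel exactly when $g^{-1}(\xi,\xi)=0$. For a fixed nonzero spatial part of $\xi$, this gives two roots $\xi_0$ of opposite signs, each with a 5-dimensional kernel. For $\xi_0=0$ the kernel is given by $\delta v=0$ and five equations on the twenty components of $\delta p$, so it has dimension at least 15. These kernels exhaust $\RR^{25}$.

The zero speed is constant. The derivative of $g^{-1}(\xi,\xi)$ along $\xi\otimes w$ is $-2g^{-1}(\xi,\xi)\,g^{-1}(\xi,b)$, which vanishes for null $\xi$. This is linear degeneracy.
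\end{proof}

\subsection{Reduction along the Hopf fibration}\label{S4.2}

Let $n:S^3\to S^2$ be the Hopf map. Identify $\RR^5$ with the trace-free symmetric $3\times3$ matrices and put $Y=\sqrt{3/2}\,(n\otimes n-\frac13I)$. Then $|Y|=1$, and $r^4Y(x/r)$ is a polynomial in $x\in\RR^4$, where $r=|x|$. The form $|dY|^2$ vanishes along the Hopf fibres, and on the contact planes it is 12 times the round metric.

The $U(2)$-equivariant maps are exactly those of the form $\phi=F(t,r)\,Y(x/r)$, since the stabilizer of a point of $S^3$ fixes only one line in $\RR^5$. Their area density is $\Lambda\sqrt W$, where
\[
\Lambda=r(r^2+12F^2),\qquad W=1+F_r^2-F_t^2 .
\]
By symmetric criticality \cite{Pa}, such a graph is minimal if and only if
\begin{equation}\label{red}
(1-F_t^2)F_{rr}+2F_tF_rF_{tr}-(1+F_r^2)F_{tt}+W\,\frac{\Lambda_rF_r-\Lambda_F}{\Lambda}=0 .
\end{equation}
For $t<0$ put $F=|t|f(y)$ with $y=r/|t|$. Then $W=1+f'^2-(f-yf')^2$, and \eqref{red} becomes
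\begin{equation}\label{ode}
(1-y^2-f^2)f''+W\Bigl(\frac{f'}y+\frac{2yf'-24f}{y^2+12f^2}\Bigr)=0 .
\end{equation}
Let $u=f/y$, and let a dot denote the derivative in $s=\log y$. Equation \eqref{ode} is equivalent to
\begin{equation}\label{uq}
\dot u=q,\qquad \Delta\,(\dot q+q)=-WP,
\end{equation}
where
\[
\Delta=1-y^2(1+u^2),\qquad W=1+(u+q)^2-y^2q^2,
\]
\[
P=\frac{(3+12u^2)\,q+(12u^2-21)\,u}{1+12u^2}.
\]
Note that $|\p_t\phi|=y|q|$.

The constant solution $(u,q)=(u_*,0)$ with $u_*=\sqrt7/2$ is a static minimal cone. It crosses the light cone $\Delta=0$ at $y_*=2/\sqrt{11}$, and along it
\begin{equation}\label{val}
W=\tfrac{11}4,\qquad P=0,\qquad P_u=\tfrac{21}{11},\qquad P_q=\tfrac{12}{11}.
\end{equation}

\subsection{Solutions regular at the centre and at the light cone}\label{S4.3}

We use the classical Briot--Bouquet theorem with a parameter $e$. Let $H(x,w,e)$ be analytic near the origin with $H(0,0,e)=0$, and suppose that no eigenvalue of $\p_wH(0,0,0)$ is a positive integer. Then the system $x\,\p_xw=H(x,w,e)$ has a unique solution $w(x,e)$ that is analytic near the origin and satisfies $w(0,e)=0$.

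\begin{lemma}\label{centre}
For small $\delta>0$, equation \eqref{ode} has a solution $f_\delta(y)=\delta\hat f_\delta(y/\delta)$ with $\hat f_\delta(\rho)=\rho^4h(\rho^2,\delta)$ near $\rho=0$. Here $h$ is analytic near the origin and $h(0,\delta)=1$. The limit $\hat f_0$ is defined for all $\rho\geq0$, and both $\hat f_0/\rho$ and $\hat f_0'$ tend to $u_*$ as $\rho\to\infty$.
\end{lemma}

\begin{proof}
The rescaled equation is
\begin{multline*}
\bigl(1-\delta^2(\rho^2+\hat f^2)\bigr)\hat f''\\
+\bigl(1+\hat f'^2-\delta^2(\hat f-\rho\hat f')^2\bigr)
\Bigl(\frac{\hat f'}\rho+\frac{2\rho\hat f'-24\hat f}{\rho^2+12\hat f^2}\Bigr)=0 .
\end{multline*}
With $x=\rho^2$ and $D=x\,\p_x$ it takes the form $D^2h+5Dh=x\,H_0(x,h,Dh,\delta)$, where $H_0$ is analytic. The Briot--Bouquet theorem applies to $w=(h-1,Dh)$, with eigenvalues $0$ and $-5$.

The claim about $\hat f_0$ is due to \cite{XYZ}; here is a short proof. For $\delta=0$ we have the static case of \eqref{red}. So the graph of $\hat f_0$ is a geodesic of the metric $\Lambda^2(dr^2+dF^2)$, and its Euclidean curvature is the normal derivative of $\log\Lambda$. Write $(r,F)=R(\cos\theta,\sin\theta)$. Then
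\[
\Lambda=R^3\omega(\theta),\qquad \omega=\cos\theta\,(1+11\sin^2\theta).
\]
Let $\theta+\varphi$ be the angle of the tangent, and let $d\sigma$ be the Euclidean arc length element divided by $R$. The geodesic equations are
\[
\frac{d\log R}{d\sigma}=\cos\varphi,\qquad\frac{d\theta}{d\sigma}=\sin\varphi,\qquad
\frac{d\varphi}{d\sigma}=-4\sin\varphi+\frac{\omega'}{\omega}\cos\varphi .
\]
They imply that $E=\omega\cos\varphi$ satisfies $dE/d\sigma=4\omega\sin^2\varphi$.

Along our geodesic $E\to1$ at the centre, and $\theta,\varphi>0$ near the centre. From any later point on we therefore have $E\ge E_0>1$. This confines $(\theta,\varphi)$ to a compact subset of $(0,\frac\pi2)\times(-\frac\pi2,\frac\pi2)$, and so $R\to\infty$. By LaSalle's principle $(\theta,\varphi)$ converges to the only equilibrium in this rectangle, given by $\varphi=0$ and $\tan\theta=u_*$.

It remains to see that the geodesic stays a graph. We have $\theta+\varphi>-\frac\pi2$. Where $\theta+\varphi=\frac\pi2$, the derivative of $\theta+\varphi$ equals $-R\Lambda_r/\Lambda<0$, so this value is never reached from below.
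\end{proof}

\begin{lemma}\label{sonic}
There are $y_0<y_*<y_1$ and analytic solutions $f^e$ of \eqref{ode} on $[y_0,y_1]$, depending analytically on a small parameter $e$, such that $f^0=u_*y$ and $u=u_*+e$ at the point where $\Delta=0$.
\end{lemma}

\begin{proof}
By \eqref{val}, the functions $(\Delta,u,P)$ can replace $(y,u,q)$ as coordinates near $(y_*,u_*,0)$. Along solutions $\dot\Delta=-2J$, where $J=y^2(1+u^2+uq)$ equals 1 at this point. With $\Delta$ as the independent variable, \eqref{uq} is equivalent to
\[
\Delta\frac{du}{d\Delta}=-\frac{\Delta q}{2J},\qquad
\Delta\frac{dP}{d\Delta}=\frac{WP_q\,P+\Delta q\,(P_q-P_u)}{2J}.
\]
The right-hand sides vanish when $\Delta=P=0$. Apply the Briot--Bouquet theorem to $w=(u-u_*-e,P)$. By \eqref{val} the eigenvalues are $0$ and $\frac32$. For $e=0$, uniqueness gives the cone.
\end{proof}

\subsection{Matching and localization}\label{S4.4}

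\begin{proposition}\label{self}
There is a nonlinear solution $\phi$ of $g^{\mu\nu}\p_\mu\p_\nu\phi=0$ that is homogeneous of degree one, smooth on $\{t\le0\}\setminus\{0\}$, and satisfies $|\p_t\phi|<1$ there.
\end{proposition}

\begin{proof}
Put $X=(u-u_*,q)$. Since $X=0$ solves \eqref{uq}, for $y\le y_0$ and small $X$ the system can be written as
\[
\dot X=\bigl(\mathsf L+O(y^2+|X|)\bigr)X,\qquad
\mathsf L=\begin{pmatrix}0&1\\-\frac{21}4&-4\end{pmatrix},
\]
where we used \eqref{val}. The eigenvalues of $\mathsf L$ are $-2\pm\frac{\sqrt5}2i$. Identify the $X$-plane with $\CC$ so that $\mathsf L$ is multiplication by $-2+\frac{\sqrt5}2i$. Choose $\ve>0$ and $y_2\in(0,y_0)$ so that, for $|X|\le\ve$, we have $|q|<1$ and the error term has norm at most $\frac12$ when $y\le y_2$. For such $X\neq0$ and $y$,
\begin{equation}\label{spiral}
\frac{d}{ds}\log|X|\le-\frac32,\qquad \frac d{ds}\arg X\ge\frac12 .
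\end{equation}

By Lemma \ref{centre} there is a point $\rho_1$ at which $\hat f_0$ has $0<|X|<\ve$. Let $X_\delta(y)$ correspond to $f_\delta$. For small $\delta$ this solution exists up to $y=\delta\rho_1$, and $X_\delta(\delta\rho_1)$ tends to the value just chosen as $\delta\to0$.

The interval $[\delta\rho_1,y_2]$ has length tending to infinity in the variable $s$, and \eqref{spiral} holds on it. On the fixed interval $[y_2,y_0]$ we have $|\dot X|\le C|X|$ for small $X$, so $\log X$ changes there by a bounded amount. Consequently $X_\delta(y_0)$ is nonzero and continuous in $\delta$, and
\[
|X_\delta(y_0)|\to0,\qquad \arg X_\delta(y_0)\to+\infty\qquad\text{as }\delta\to0,
\]
for a continuous branch of the argument.

Let $\gamma(e)$ be the value of $X$ at $y_0$ for the solution $f^e$ of Lemma \ref{sonic}. This curve is analytic and $\gamma(0)=0$. For $e\ne0$ we have $\gamma(e)\ne0$, since otherwise $f^e$ would coincide with the cone. Hence for small $e>0$ the modulus $|\gamma(e)|$ is strictly increasing and $\arg\gamma(e)$ is bounded.

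Define $e(\delta)>0$ by $|\gamma(e(\delta))|=|X_\delta(y_0)|$. The continuous function $\arg X_\delta(y_0)-\arg\gamma(e(\delta))$ tends to $+\infty$, so it lies in $2\pi\mathbb Z$ along a sequence $\delta_j\to0$. For these values $f_{\delta_j}$ and $f^{e(\delta_j)}$ have the same 1-jet at $y_0$. They join to an analytic solution $f_j$ on $[0,y_1]$, and $f_j$ converges smoothly to the cone on $[y_0,y_1]$.

For $y\ge y_1$ use the variable $\tau=1/y=|t|/r$. Then $F=r\,u(\tau)$, and \eqref{uq} becomes
\[
(1+u^2-\tau^2)\,u_{\tau\tau}=WP,\qquad q=-\tau u_\tau,\qquad W=1+(u+q)^2-u_\tau^2 .
\]
This equation is regular along the cone on the closed interval $0\le\tau\le1/y_1$. For large $j$ our solution therefore extends to that interval, and converges smoothly to $u_*$ on it.

The corresponding $\phi$ is smooth up to $t=0$ away from the origin. It is smooth along the axis $r=0$, $t<0$, because $f_j$ is $y^4$ times an analytic function of $y^2$ and $r^4Y$ is a polynomial. It is not linear, since it vanishes to exactly fourth order on the axis.

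Finally consider $|\p_t\phi|=y|q|=|u_\tau|$. It is $O(\delta_j)$ for $y\le\delta_j\rho_1$. It is at most $y_0<1$ for $\delta_j\rho_1\le y\le y_0$, and it tends to zero uniformly for $y\ge y_0$. So any large $j$ gives the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The structural claims are Lemma \ref{LD}. Let $\phi$ be as in Proposition \ref{self}. Its gradient is homogeneous of degree zero and continuous on the closed lower hemisphere, so it takes values in a compact subset of $G$.

Choose a function $0\le\chi\le1$ on $\RR^4$ that equals 1 for $1\le r\le4$ and is supported in $\frac12\le r\le5$. At $t=0$ the Cauchy data $(\chi\phi,\chi\p_t\phi)$ are smooth and compactly supported, and they satisfy $|v|<1$. Solving \eqref{sym} backwards, we get a smooth solution $\tilde\phi$ on $[-T,0]\times\RR^4$ for some $T\in(0,1)$. It has compact support, and its gradient lies in a compact subset of $G$.

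Since the speed of propagation is at most 1, we have $\tilde\phi=\phi$ for $2\le r\le3$. The map equal to $\phi$ for $r\le3$ and to $\tilde\phi$ for $r\ge2$ is therefore a smooth solution on $[-T,0)\times\RR^4$. It is supported in a fixed ball, and its gradient $U$ stays in a compact subset of $G$.

For $r\le3$ the derivative $\nabla_xU$ is homogeneous of degree $-1$, and it does not vanish identically in the region $r\le|t|$. Hence $\sup_x|\nabla_xU|\ge c/|t|$. A translation in time completes the proof.
\end{proof}

\section{Outlook}\label{S5}

Majda's conjecture fails for timelike minimal submanifolds, one of the standard examples of linear degeneracy. It holds for two-component zero-curvature systems in $2+1$ dimensions, where the evolution preserves a complex surface.

Several questions remain. Theorems \ref{T1} and \ref{T2} are proved for $C^\infty$ data, and we have not tried to reach the threshold $s>2$. The Cauchy problem for the Pavlov equation in \cite{GSW} is posed on a characteristic plane, so it is not covered. Theorem \ref{T3} leaves open the conjecture for general systems in space dimensions 1, 2 and 3, for minimal graphs of codimension one, and for generic data.

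The twistor discs of a three-dimensional solution have normal bundles of rank one. This is why \eqref{e3} is a scalar problem and is always solvable. For zero-curvature structures in higher dimensions, such as those of \cite{KM}, the normal bundle has higher rank and its splitting type can jump. It would be interesting to know whether such jumps are the only source of singularities there.

\end{document}
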